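# Bounded generation of isotropic arithmetic groups of higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every higher-rank $S$-arithmetic subgroup of an isotropic absolutely almost simple group over a number field is a finite product of cyclic subgroups. In particular, all non-uniform irreducible higher-rank lattices are boundedly generated. We also prove that all conjugacy classes and all words have finite width in these arithmetic groups.

## 1. Introduction

Let $K$ be a number field, $S$ a finite set of places containing the archimedean ones, and $O$ the ring of $S$-integers. Throughout, $G\subset SL_n$ is a simply connected, absolutely almost simple $K$-group with
$$\operatorname{rank}_KG\ge1,\qquad \sum_{v\in S}\operatorname{rank}_{K_v}G\ge2 .$$
Fix a maximal $K$-split torus $T$, its centralizer $M$, the relative root system $\Phi$, and opposite minimal parabolic subgroups $P^\pm=MU^\pm$. For a subgroup $H$ and $0\ne a\in O$, let $H(a)$ be the group of matrices in $H(O)$ congruent to $1$ modulo $a$.

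A group is *boundedly generated* if it is a product of finitely many cyclic subgroups. It is a long-standing conjecture that $G(O)$ is boundedly generated; see [ER] and [AM1, §1.2]. The main known cases are:

- $SL_n$ for $n\ge3$ (Carter–Keller [CK]);
- split groups and most quasi-split groups of $K$-rank at least two (Tavgen [Ta]);
- $SL_2$ (Carter–Keller–Paige [Mo], Morgan–Rapinchuk–Sury [MRS]);
- orthogonal groups in at least five variables, if the Witt index is at least two or $S$ contains a finite place (Erovenko–Rapinchuk [ER]);
- $SL_d$, $d\ge3$, over certain orders in division algebras (Avni–Meiri [AM2]).

Isotropy is necessary, by Corvaja–Rapinchuk–Ren–Zannier [CRRZ]. We prove the conjecture in full, with a bound that is uniform in the level.

**Theorem 1.** *There is an integer $r$ such that, for every integer $q\ge1$, the set $(U^+(q)U^-(q))^r$ contains a finite-index subgroup of $G(O)$.*

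**Corollary 2.** *Every $S$-arithmetic subgroup of $G(K)$ is boundedly generated. So is every non-uniform irreducible lattice in a connected semisimple Lie group with finite centre, no compact factors, and real rank at least two.*

New cases include the lattices of $\mathbb Q$-rank one in $SL_3(\mathbb R)$, the groups $SO(m,1)(\mathbb Z[\sqrt2])$ for $m\ge4$, and $SL_2$ over an order in a cubic division algebra over $\mathbb Q$.

**Theorem 3.** *Let $\Gamma\subset G(K)$ be $S$-arithmetic. There is an integer $r$ such that, for every noncentral $\sigma\in\Gamma$, the set of products of at most $r$ conjugates of $\sigma^{\pm1}$ contains a finite-index subgroup of $\Gamma$. Consequently:*

1. *every conjugacy class and every word has finite width in $\Gamma$;*
2. *every conjugation-invariant norm on $\Gamma$ is bounded, and is either discrete or precompact.*

Part 1 answers, for isotropic groups, the question of Burger and Monod on commutator width (see [AM1, §1.2]). Part 2 gives the dichotomy property of [PSS], proved there for special linear groups. We do not obtain explicit values of $r$.

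**Method.** For Theorem 3 we use Preusser's reverse decomposition of unipotents [Pr]. Given $\sigma$, he chooses $\tau$, depending on $\sigma$, so that $\sigma\tau\sigma^{-1}$ lies in a parabolic subgroup. A fixed number of commutators then extracts a root element, and partial results are combined by a partition of unity. In rank one we take $\tau$ in the intersection of two opposite parabolic subgroups, and we combine choices with coprime levels or coprime orders (§8). The rank-one argument in §4 has a similar form.

The use of ultrapowers comes from [Mo] and [AM1]. Intersections of parabolic subgroups were used, without bounds, by Raghunathan [Ra] and Venkataramana [Ve]. The approach to centrality through commuting lifts follows Prasad–Rapinchuk [PRp].

## 2. Preliminaries

We use standard approximation theorems freely; see [PlR]. We write $[x,y]=xyx^{-1}y^{-1}$. In $SL_2$, the elementary matrices are $x_\pm(a)$, and $h(a)=\operatorname{diag}(a,a^{-1})$.

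Fix a nonprincipal ultrafilter on $\mathbb N$. Boldface denotes ultrapowers: $\mathbf Z,\mathbf Q,\mathbf K,\mathbf O$, and $\mathbf A\supset\widehat{\mathbf O}$ for the adeles outside $S$ and their integers. Statements about number fields apply to internal objects by Łoś's theorem ("transfer"). In particular, powers $t^m$ with $m\in\mathbf Z$ make sense. However, **generated subgroups and subrings are meant in the ordinary sense, using finitely many operations**. This is the source of all bounds.

A *level* is a positive element of $\mathbf Z$, and *deep* means sufficiently divisible. Congruences modulo levels define topologies on the $\mathbf K$-points and $\mathbf A$-points of affine varieties. Openness of such sets refers to these topologies. Put
$$F(q)=\langle U^+(q),U^-(q)\rangle\subset G(\mathbf K).$$
This group is normalized by $M(\mathbf O)$.

**Lemma 2.1.** *Let $Y=Y^{-1}\ni1$ be a subset of a group. Suppose that among any $r+1$ elements of the group, two satisfy $\gamma^{-1}\gamma'\in Y$. Then $Y^{2r}$ is a subgroup of index at most $r$.*

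*Proof.* The hypothesis bounds the index of $\langle Y\rangle$. It also forbids a list of elements of $Y$-lengths $0,2,\dots,2r$. ∎

**Lemma 2.2.** *Let $H$ be $G$ or a vector group, and let $f:X\to H$ be a dominant $K$-morphism with $X$ geometrically integral. There is $r$ such that $H(O_v)=(f(X(O_v))f(X(O_v))^{-1})^r$ for almost all $v$.*

*Proof.* Shrink $X$ so that $f$ is smooth. By Lang–Weil, the image of $X(k_v)$ has density bounded below in $H(k_v)$, where $k_v$ is the residue field. The group $H(k_v)$ is generated by $p$-elements, $p=\operatorname{char}k_v$, so it has no proper subgroup of index less than $p$. Apply Lemma 2.1 and Hensel's lemma. ∎

In particular, for almost all $v$, the group $G(O_v)$ is a product of a fixed number of copies of $U^\pm(O_v)$.

Say that a subgroup $N$ *contains the line of* a nilpotent $X\in\mathfrak g(\mathbf K)$ if $\exp(q\mathbf OX)\subset N$ for some level $q$.

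**Lemma 2.3.** *Let $H$ be a unipotent subgroup. The $X\in\mathfrak h(\mathbf K)$ whose lines lie in $N$ form a Lie subalgebra. It is an ideal if an open subgroup of $H(\mathbf K)$ normalizes $N$. If it is all of $\mathfrak h(\mathbf K)$, then $N\cap H(\mathbf K)$ is open.*

*Proof.* By the Campbell–Hausdorff formula, $\exp(X+Y)$ and $\exp[X,Y]$ are fixed words in rational powers of $\exp X$ and $\exp Y$. The second assertion follows from Zariski density of open subgroups. For the third, use coordinates of the second kind. ∎

If $\operatorname{rank}_KG\ge2$ and $\alpha\in\Phi$, then
$$\mathfrak g_\beta=\sum_{\gamma+\delta=\beta,\ \ \gamma,\delta\notin\mathbb Q\alpha}[\mathfrak g_\gamma,\mathfrak g_\delta]\qquad(\beta\in\Phi\cap\mathbb Q\alpha).\tag{2.1}$$
Indeed, for $\mathfrak n=\bigoplus_{\gamma\notin\mathbb Q\alpha}\mathfrak g_\gamma$, the space $\mathfrak n+[\mathfrak n,\mathfrak n]$ is a nonzero ideal of $\mathfrak g$.

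The next lemma is a variant of an argument of Serre and Carter–Keller–Paige.

**Lemma 2.4.** *There is $e=e(K,n)$ with the following property. Let $a\in O$ be prime to a nonzero ideal $\mathfrak b$, and let $m\ge1$. There is a nonzero $a'\equiv a\pmod{\mathfrak b}$ such that, for all $k$, the gcd of $m$ and the exponent of $GL_n(O/a'^k)$ divides $e$.*

*Proof.* Put $D=n!\,[K:\mathbb Q]$. For each prime $\ell$, let $k_\ell\ge1$ be least such that $(\mathbb Z/\ell^{k_\ell})^\times$ contains three distinct $D$-th powers. Almost all $k_\ell$ equal $1$. Put $e=\prod\ell^{k_\ell-1}$.

Choose an algebraic integer $a_1\equiv a\pmod{\mathfrak b}$ prime to $m$. Choose $z\in\mathbb Z$ prime to $m\mathfrak b$ with
$$z^D\not\equiv1,\ N_{K/\mathbb Q}(a_1)^{n!}\pmod{\ell^{k_\ell}}\qquad(\ell\mid m).$$
Dirichlet's theorem gives totally positive prime elements $\pi_1\equiv z$ and $\pi_2\equiv a_1z^{-1}$ modulo $\mathfrak b$ and all these $\ell^{k_\ell}$. Up to a power of the residue characteristic, which is prime to $m$, the exponent of $GL_n(O/\pi_i^k)$ divides $N(\pi_i)^{n!}-1$. Take $a'=\pi_1\pi_2$. ∎

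**Lemma 2.5.** *Let $t_0\in GL_n(O)$ and $j\ge1$. There are a positive power $t_1\equiv1\pmod j$ of $t_0$ and an integer $c\ge1$ with the following property. For every $Q\ge1$, every $y\in c\mathbb Z$ can be written*
$$y=p_1+p_2+p_3-p_4-p_5-p_6 ,$$
*where the $p_i\equiv1\pmod j$ are arbitrarily large primes, and $t_1$ has order prime to $Q$ modulo every power of each $p_i$. The same holds for any positive power of $t_1$.*

*Proof.* Put $d=(n[K:\mathbb Q])!$. The order of $t_0$ modulo $p^k$ divides $p^d-1$ times a power of $p$. We may assume that all primes $\le2d+2$ divide $j$. Choose a multiple $f$ of $(1+j)^d-1$ with $t_1=t_0^f\equiv1\pmod j$, and put $c=jf$.

Choose $a\equiv1+j$ modulo the part of $c$ supported on the primes dividing $j$. For each other prime $\ell\mid Q$, require that neither $a$ nor $a+y$ be a root of $x(x^d-1)$ modulo $\ell$. Let $m$ be the product of these moduli. Every large prime congruent to $a$ or $a+y$ modulo $m$ has the required properties.

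By the three primes theorem in progressions [Ay], a large odd integer congruent to a sum of three invertible classes modulo $m$ is a sum of three large primes in those classes. Apply this to a large $B\equiv3a$, and to $B+y\equiv(a+y)+a+a$. ∎

We will use this with the following observation:

(2.2) *If, for each level $Q$, a subgroup contains $t^{m\mathbf Z}$ for some level $m$ prime to $Q$, then it contains $t$.*

Indeed, it contains $t^{m\mathbf Z}$ and $t^{m'\mathbf Z}$ for two coprime levels $m,m'$.

## 3. Groups of $K$-rank one

In this section the positive roots are $\alpha$ and possibly $2\alpha$.

Over $\overline K$, each of $\mathfrak g_{\pm\alpha}$ is a sum of pairwise nonisomorphic irreducible $M$-modules, indexed by the absolute simple roots restricting to $\alpha$ [ABS]. These roots form one Galois orbit, of size at most two [Ti]. Let $E/K$ be the corresponding extension, and $O_E$ the integral closure of $O$ in $E$. Then $\mathfrak g_{\pm\alpha}$ is $K$-irreducible with endomorphism field $E$. The centre of $M/Z(G)$ is $R_{E/K}\mathbb G_m$, and $\lambda$ in it acts on $\mathfrak g_{\pm\alpha}$ by $\lambda^{\pm1}$.

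Each nonzero $Y\in\mathfrak g_\alpha(K)$ belongs to a unique $\mathfrak{sl}_2$-triple $(Y,\alpha^\vee,\iota Y)$. The map $\iota:\mathfrak g_\alpha\dashrightarrow\mathfrak g_{-\alpha}$ is birational, and $\iota(\lambda Y)=\lambda^{-1}\iota Y$ for $\lambda\in E^\times$. Also $[Y,\mathfrak g_\alpha]=\mathfrak g_{2\alpha}$. Let $\varphi_Y:SL_2\to G$ be the associated homomorphism. Then
$$\exp Y=\exp(\iota Y)\,w_Y\exp(\iota Y),\tag{3.1}$$
where $w_Y$ represents the nontrivial Weyl element. The automorphism $\theta_Y$ of $M$ induced by $w_Y$ satisfies $\theta_{\lambda Y}=\theta_Y$.

Define a connected normal subgroup $M'\subset M$ as follows.

- **(a)** If $|S|\ge2$, let $M'=T$.
- **(b)** If $S=\{v\}$ and $M^{\rm der}$ is $K_v$-isotropic, let $M'$ be the product of its $K_v$-isotropic $K$-simple factors. This group is simply connected and has strong approximation.
- **(c)** Otherwise $S=\{v\}$, and the rank hypothesis forces $E/K$ to be quadratic and split at $v$. Let $M'$ be the one-dimensional $K$-anisotropic central torus of $M$.

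In each case, congruence subgroups of $M'(O)$ are Zariski dense in $M'$, and the normalizer of $T$ preserves $M'$. The kernel of $M$ on $\mathfrak g_{\pm\alpha}$ is $Z(G)$. By irreducibility, $M'$ has no nonzero fixed vector there.

Let $\mathcal A\subset\operatorname{End}(\mathfrak g_{-\alpha})$ be the $K$-span of $M'(K)$. It is semisimple. Its centre is fixed by the connected group $M$, and so lies in $E$. Thus $\mathcal A$ is simple.

All of this transfers to $\mathbf K$. Put $W=\mathfrak g_{-\alpha}(\mathbf K)$, the abelianization of $U^-(\mathbf K)$.

**Lemma 3.1.** *Let $N\le G(\mathbf K)$. Either of the following conditions implies that $N\cap U^-(\mathbf K)$ is open.*

1. *For every level $q$, the image of $N\cap U^-(q)$ in $W$ is open.*
2. *An open subgroup of $P^-(\mathbf K)$ normalizes $N$, and $N$ contains some $g\in P^-(\mathbf K)$ whose Levi component $m$ lies in $M'$ and acts nontrivially on $W$.*

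*The same holds with signs reversed.*

*Proof.* Under (1), commutators give an open subgroup of $\exp\mathfrak g_{-2\alpha}(\mathbf K)$ inside $N$. For deep $q$, we can therefore remove the $\mathfrak g_{-2\alpha}$-coordinate of any element of $N\cap U^-(q)$ without leaving $N$. Apply Lemma 2.3.

Under (2), the commutators $[g,x]$ show that the image in (1) contains $(m-1)W_0$ for an open subgroup $W_0\subset W$. This image is stable under some $M'(j)$. Since $\mathcal A$ is simple, finitely many $M'(j)$-translates of $(m-1)W$ span $W$. So (1) holds. ∎

## 4. Conjugating the groups $F(q)$

**Proposition 4.1.** *For every $g\in G(\mathbf K)$ and every level $q$, the group $gF(q)g^{-1}$ contains some $F(q')$.*

*Proof.* This is clear for $g\in M(\mathbf K)$. Since $M(\mathbf K)$ and the root elements generate $G(\mathbf K)$, we may assume $g=\exp Y_0$ with $0\ne Y_0\in\mathfrak g_\alpha(\mathbf K)$. Put $F'=gF(q)g^{-1}$.

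Suppose the $K$-rank is at least two. For $\gamma\notin\mathbb Q\alpha$, the roots $\alpha,\gamma$ are positive for a common ordering. By Lemma 2.3, $F(q)$ meets the corresponding unipotent group in an open subgroup, and hence so does $F'$. Thus $F'$ contains all lines in such $\mathfrak g_\gamma$. Now (2.1) and Lemma 2.3 finish the proof.

Suppose the rank is one. Since $\exp\mathfrak g_{\pm\alpha}$ generates $U^\pm$, we may assume that $\alpha$ is the simple root. The group $F'\cap U^+$ is open, and we must show that $F'\cap U^-$ is open.

**Step 1: extracting unipotents.** The group $F'$ is normal in $F^\sharp=gF(q)M(q)g^{-1}$. The set
$$\Omega=\{Y\in\mathfrak g_\alpha(\mathbf K)\setminus0:\ \exp Y\in gU^+(q)\}$$
is open and nonempty. It is therefore Zariski dense, even after restriction of scalars to $\mathbf Q$. Choose finitely many $Y_i\in\Omega$ such that the $X_i=\iota Y_i$ span $W$ over $\mathbf Q$, and put $\theta_i=\theta_{Y_i}$.

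For a deep level $j$, we have $\lambda Y_i\in\Omega$ for all $\lambda\in1+j\mathbf O_E$. We also have $[g^{-1},M(j)]\subset U^+(q)$, so $M(j)\subset F^\sharp$. Put
$$x=\exp(\lambda Y_i),\qquad y=\exp(\lambda^{-1}X_i),\qquad d_\lambda=N_{E/K}(\lambda)^{2n}.$$
Then $F'=xF(q)x^{-1}$, and $xtx^{-1}\in F't$ for $t\in M(j)$.

The denominators of $y^{\pm1}$ divide a fixed multiple of $N_{E/K}(\lambda)^n$. So, for deep $j$ independent of $\lambda$, and for $t\in M(jd_\lambda)$, the element $\tau=y^{-1}ty$ lies in $U^-(q)t$. By (3.1), conjugation by $x$ keeps $\tau$ in $P^-$:
$$y\,\theta_i(t)\,y^{-1}=x\tau x^{-1}\in F't.\tag{4.1}$$

Let $N=F'$ if every $\theta_i$ is trivial on $M'$, and let $N=F^\sharp$ otherwise. Fix any level $q_1$, and let $\Lambda$ be the image of $N\cap U^-(q_1)$ in $W$. After deepening $j$, (4.1) gives $[y,t]\in N\cap U^-(q_1)$ for $t\in M'(jd_\lambda)$. Thus $\Lambda$ is $M(j)$-stable, and
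$$(t-1)\lambda^{-1}X_i\in\Lambda\qquad\bigl(\lambda\in1+j\mathbf O_E,\ t\in M'(jd_\lambda)\bigr).\tag{4.2}$$
We show that $\Lambda$ is open. Note that for each $Z\in W$, the set $\{t\in M(j):(t-1)Z\in\Lambda\}$ is a subgroup.

**Step 2: case (b).** Let $\mathcal R\subset\mathcal A\otimes\mathbf K$ be the ring generated by $M'(j)$. It preserves $\Lambda$.

The closure of $\mathcal R$ contains an open subgroup. To see this, note that a sufficiently long alternating sum $(M')^r\to\mathcal A$ is dominant, because differences of elements of $M'$ span a nonzero ideal. Apply Lemma 2.2 at almost all places not dividing $j$, the implicit function theorem at the remaining places, and strong approximation for $M'$. The number of summands does not depend on $j$, so the statement transfers.

By Formanek and Razmyslov, there is a multilinear noncommutative polynomial over $\mathbb Z$ whose values on $\mathcal A$ are central and not all zero. Its values on an open subgroup include $c\mathbf O$ for some level $c$. Hence every nonzero $a\in c\mathbf O$ is a limit of elements $\rho\in\mathcal R\cap\mathbf E$.

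Choose such a $\rho$ with $\lambda=\rho/a\equiv1\pmod j$. Multiplying (4.2) by $\rho$ gives $(t-1)aX_i\in\Lambda$ for $t\in M'(jd_\lambda)$. Repeat with $\lambda'\equiv1\pmod{jd_\lambda}$. Strong approximation gives
$$M'(jd_\lambda)M'(jd_{\lambda'})=M'(j).$$
So $c\mathbf O(t-1)X_i\subset\Lambda$ for all $t\in M'(j)$. The vectors $(t-1)X_i$ span $W$, so $\Lambda$ is open.

**Step 3: cases (a) and (c).** Choose $t_0\in M'(O)$ of infinite order. It acts on $W$ by some $\varepsilon_0\in O_E^\times$. In case (a), arrange that $\varepsilon_0$ has negative valuation at all finite places of $S$. Since $\dim M'=1$, there is $b\ge1$ such that all eigenvalues of the matrix $t_0^b$ are powers of $\varepsilon_0$.

Take $t_1,c$ from Lemma 2.5, by transfer. We may assume that $t_1$ acts on $W$ by $\varepsilon\equiv1\pmod j$. Write $[k]=(\varepsilon^k-1)/(\varepsilon-1)$. Since $[k+1]=\varepsilon[k]+1$, this sequence is purely periodic modulo every level.

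Fix a level $Q_0$. Let $Q$ be a multiple of $Q_0$ and of the period of $[k]$ modulo $jQ_0$. Let $p$ be a large prime as in Lemma 2.5. Choose a positive $k\equiv1\pmod Q$ divisible by the order of $t_1$ modulo $p$. Then $\lambda=[k]/p$ is integral, congruent to $1$ modulo $j$, and prime to $Q_0$.

Modulo each prime dividing $d_\lambda$, the matrix $t_1^{bk}$ is unipotent. So the order $m$ of $t_1^b$ modulo $jd_\lambda$ is prime to $Q_0$. Multiplying (4.2) by $\varepsilon^k-1$ gives
$$(t-1)(\varepsilon-1)\,pX_i\in\Lambda\qquad(t\in t_1^{bm\mathbf Z}).$$
Adding six such relations, we obtain the same statement with $p$ replaced by any $a\in c\mathbf Z$, and with another $m$ prime to $Q_0$. By (2.2),
$$(\varepsilon^b-1)(\varepsilon-1)\,c\mathbf Z\,X_i\subset\Lambda .$$
Thus $\Lambda$ contains a full $\mathbf Z$-lattice of $W$. If $S$ has no finite places, this lattice is open. Otherwise its translates under $\varepsilon^{\mathbf Z}$ cover an open subgroup.

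**Step 4.** By Lemma 3.1(1), $N\cap U^-$ is open. If $N=F'$, we are done. Otherwise an open subgroup of $P^-$ normalizes $F'$, and some $\theta_i$ is nontrivial on $M'$. By (4.1) with $\lambda=1$, the group $F'\cap P^-$ contains elements with Levi component $\theta_i(t)t^{-1}$, for all $t\in M'(j)$. One of these acts nontrivially on $W$, so Lemma 3.1(2) applies. ∎

## 5. Different places commute

By Proposition 4.1, the groups $F(q)$ form a neighbourhood basis of $1$ for a Hausdorff group topology on $G(\mathbf K)$. Let $\widehat G$ be the two-sided completion. The closure $\overline F(q)$ is an open subgroup of $\widehat G$, and $\overline F(q)\cap G(\mathbf K)=F(q)$.

Let $\pi$ be the natural map from $\widehat G$ to the congruence completion of $G(\mathbf A)$. If $H$ is a conjugate of $U^+$, the inclusion of $H(\mathbf K)$ extends to a continuous homomorphism $s:H(\mathbf A)\to\widehat G$ with $\pi s=\mathrm{id}$. These maps agree on intersections and respect conjugation by $G(\mathbf K)$. Also $s(U^\pm(q\widehat{\mathbf O}))\subset\overline F(q)$.

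For an internal set $V$ of places outside $S$, let $\mathbf A_V$ be the corresponding factor of $\mathbf A$, and put
$$\widehat G_V=\langle s(U^+(\mathbf A_V)),\,s(U^-(\mathbf A_V))\rangle .$$

**Proposition 5.1.** *If $V_1\cap V_2=\varnothing$, then $\widehat G_{V_1}$ and $\widehat G_{V_2}$ commute.*

*Proof.* In rank at least two, fix $\alpha\in\Phi$. By (2.1) and the Campbell–Hausdorff formula, $\widehat G_{V_2}$ is generated by the $s(\exp\mathfrak g_\gamma(\mathbf A_{V_2}))$ with $\gamma\notin\mathbb Q\alpha$. These commute with $s(\exp\mathfrak g_\alpha(\mathbf A_{V_1}))$, as one sees inside a common unipotent group.

In rank one, fix $0\ne Y\in\mathfrak g_\alpha(\mathbf K)$ and put $\varphi=\varphi_Y$. Let $C_Y$ be the intersection of the closures in $\widehat G$ of the groups $\varphi(SL_2(q))$. Let $Z$ be its centralizer in $G(\mathbf K)$. Both are normalized by $\varphi(SL_2(\mathbf K))$.

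**Step 1: $t_0^e\in Z$ for all $t_0\in M(O)$,** where $e$ comes from Lemma 2.4.

Let $q$ be a deep level, so that $\varphi$ is integral away from $q$. Choose a power $q'$ of $q$ with $\varphi(x_\pm(q'\widehat{\mathbf O}))\subset U^\pm(q\widehat{\mathbf O})$. Consider
$$\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}=x_-(c/a)\,h(a)\,x_+(b/a)\in SL_2(q').$$
Conjugation by $t\in M(a^{2n})$ fixes $\varphi(h(a))$. It changes the images of the other two factors by elements of $U^\mp(q)$, as one checks place by place. So $M(a^{2n})$ stabilizes the double coset $F(q)\varphi(\gamma)F(q)$.

If $b=0$, then $a$ is a unit and $M(a^{2n})=M(\mathbf O)$. Otherwise, right multiplication by $x_-(q'\mathbf O)$ replaces $a$ by any $a'\equiv a\pmod{bq'}$, without changing the double coset. By Lemma 2.4, we can make the gcd of the orders of $t_0$ modulo $a^{2n}$ and $a'^{2n}$ divide $e$. Thus $t_0^e$ stabilizes the double coset.

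For $z\in C_Y$ we obtain $t_0^ezt_0^{-e}\in\overline F(q)z\overline F(q)$ for all deep $q$. Hence $t_0^e$ commutes with $z$.

**Step 2: $\varphi(SL_2(\mathbf K))\subset Z$.**

Suppose $\exp(Y'+Y'')\in Z$, with $Y'\in\mathfrak g_\alpha$ and $Y''\in\mathfrak g_{2\alpha}$. Its conjugates $\exp(a^2Y'+a^4Y'')$ commute, and the group they generate contains $\exp(\mathbf KY')$. So the image $W_1$ of $Z\cap U^+$ in $\mathfrak g_\alpha(\mathbf K)$ is a subspace, and $\exp W_1\subset Z$.

By Step 1, $Z\cap M'$ is Zariski dense in $M'$. It preserves $W_1$, and commutators with $\exp Y$ show that it fixes $Y$ modulo $W_1$. Since $M'$ is reductive and has no nonzero fixed vector in $\mathfrak g_\alpha$, we get $Y\in W_1$. The normal closure of $x_+(\mathbf K)$ is $SL_2(\mathbf K)$, which proves the claim.

**Step 3.** Put $\tilde x_\pm=s\circ\varphi\circ x_\pm$. By continuity, $\tilde x_\pm(\mathbf A)$ centralizes $C_Y$. A word in these elements whose value in $SL_2(\mathbf A)$ is $1$ lies in $C_Y$, as one sees by approximating its letters by rational ones.

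So for $b\in\mathbf A_{V_2}$, taking the commutator with $\tilde x_-(b)$ defines a homomorphism from the perfect group $\langle x_\pm(\mathbf A_{V_1})\rangle$ to an abelian group. It is therefore trivial.

Thus $s(\exp Y_{V_1})$ commutes with $s(\exp(\iota Y)_{V_2})$ for every $Y$. If $V_1,V_2$ are internally finite, weak approximation shows that the pairs $(Y_{V_1},(\iota Y)_{V_2})$ are dense in $\mathfrak g_\alpha(\mathbf A_{V_1})\times\mathfrak g_{-\alpha}(\mathbf A_{V_2})$. Adeles with internally finite support are dense, and $\exp\mathfrak g_{\pm\alpha}$ generates $U^\pm$. The proposition follows. ∎

## 6. A Kneser–Tits theorem with approximation

This section concerns the ordinary field $K$.

**Proposition 6.1.** *There is a tuple $(u_1^0,\dots,u_r^0)\in U^+(K)\times U^-(K)\times\cdots$, with trivial product in the free product $U^+(K)*U^-(K)$, which has the following property. Fix a finite set $V$ of places outside $S$ and a $V$-adic neighbourhood of the tuple. Then every element of a sufficiently deep congruence subgroup of $G(O)$ is the product of a $K$-rational tuple in that neighbourhood.*

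For a field $F\supset K$, let $G(F)^+$ be the subgroup generated by unipotent elements. It is generated by $U^\pm(F)$ [BT, §6]. A point of a group $H$ is *$R$-trivial* if it is joined to $1$ by an $F$-rational map $\mathbb A^1\dashrightarrow H$ regular at $0$ and $1$. Such points form a subgroup $RH(F)$. We use the following known results.

- **(K1)** $G(F)^+=RG(F)$ [Gi, Théorème 7.2]. For connected linear groups $H$, the set $H(F)/R$ is a stable birational invariant [CS]. In particular, $G(F)/R$ is trivial if and only if $M(F)/R$ is.
- **(K2)** $G(F)=G(F)^+$ if $F$ is local, if $G_F$ is quasi-split, or if $G_F$ is classical and its underlying algebra has index at most $3$ ([PlR, §7.2], [Gi]). The same holds for the index ${}^2E_{6,1}^{29}$ [Ga].
- **(K3)** In $F$-rank at least two, $G(F)=G(F)^+$ follows from the same equality for the rank-one subgroups attached to the simple relative roots [PRg].

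**Lemma 6.2.** *If $G$ is not of type $A$, then $G(F)=G(F)^+$ for every field $F\supset K$.*

*Proof.* Index equals exponent over number fields, so (K2) covers the classical types. For the others, use the list of indices over number fields in [Ti].

Suppose $G$ has type $E_6$, $E_7$ or $E_8$, and $G_F$ has rank at least two. The subgroups in (K3) are classical; for $E_7$ and $E_8$ this is because the Bourbaki vertices $1$ and $6$ are already distinguished over $K$. Their underlying algebras come from Tits algebras of $G$, and so have index at most $3$. Other exceptional groups of rank at least two are quasi-split. In view of (K2), three indices over $K$ remain.

For $F_{4,1}^{21}$, the group $M/T$ is a special orthogonal group, so $M$ is rational.

For ${}^{3,6}D_{4,1}^9$, we have $M=\{x\in Q^\times:\operatorname{Nrd}x\in K^\times\}$, where $Q$ is a quaternion algebra over a cubic field $L$. By weak approximation, $Q$ contains a quadratic field $K(\sqrt a)$. Write $x=y+z$, with $y\in K(\sqrt a)$ and $z$ in a fixed complement. The condition on $x$ becomes $\operatorname{Trd}(y\bar z)+\operatorname{Nrd}z=0$ in the vector space $L/K$. For generic $z$, these two linear equations determine $y$. So $M$ is rational.

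For ${}^2E_{6,1}^{35}$, the kernel of $\mu:M\to M/M^{\rm der}=\mathbb G_m$ is $SU(B)$, with $B$ of degree $6$ and index dividing $3$. Its points over every field are $R$-trivial, by [CM] and the vanishing of $SK_1$ and $SUK_1$ in squarefree index.

Choose a cubic extension $K_3/K$ splitting $B$. Then $G_{K_3}$ has rank at least two. Otherwise its anisotropic kernel would come from a six-dimensional hermitian form that is definite at a real place, and no real form of $E_6$ has anisotropic kernel $A_5$.

So every $m\in M(F)$ becomes $R$-trivial over $F\otimes K_3$. The norm principle [Me] states that $N_{F'/F}\,\mu(RM(F'))\subset\mu(RM(F))$ for finite $F'/F$. It gives $\mu(m)^3\in\mu(RM(F))$. Also $\mu(m)^2\in\mu(T(F))$. Hence $m\in RM(F)$. ∎

In type $A$ the conclusion of Lemma 6.2 can fail. We use the following substitute, valid in all types.

**Lemma 6.3.** *There exist a smooth morphism $p:\mathcal Z\to G$ which is a product of morphisms $\mathcal Z\to U^\pm$, a point $z_0\in\mathcal Z(K)$, a finite set $V_0\supset S$ outside which $g_0=p(z_0)$ is integral, and an infinite set $V_*$ of places, with the following property.*

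*Suppose $g\in G(K)$ is sufficiently close to $g_0$ at $V_0$ and integral outside $V_0\cup V_*$. Then, for every finite $V$, the $K$-points of $p^{-1}(g)$ are dense in $\prod_{v\in V}p^{-1}(g)(K_v)$.*

*Proof.* Outside type $A$, apply Lemma 6.2 to the generic point of $G$, and take $\mathcal Z$ to be a suitable open subset of $G$.

In type $A$, write $G=SU(A,*)$. Here $A=M_m(D)$ has centre a quadratic étale algebra $K'$, and the hermitian form has a hyperbolic plane as a summand. Inner forms correspond to $K'=K\times K$.

Choose a cyclic extension $K_1/K$, of degree $d$, that splits $A$. Let $V_*$ be the set of places that split completely in $K_1$. For a commutative $K$-algebra $B$, let $\nu:B\otimes K_1\to B$ be the norm.

For regular semisimple $g$ with $x=(1+g)/2$ invertible, put $L=K'[g]$, and let $L_0$ be its $*$-fixed subalgebra. Since $x/x^*=g$, the element $\operatorname{Nrd}x$ is $*$-fixed. Let $\mathcal Z$ be the variety of tuples $(g,s,z,b)$ with
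$$s\in L_0^\times,\qquad z\in(L\otimes K_1)^\times,\qquad b\in K_1^\times,$$
$$x=s\,\nu(z),\qquad\operatorname{Nrd}x=N_{L_0/K}(s)\,\nu(b).\tag{6.1}$$
The projection $p$ to $G$ is smooth, and its nonempty geometric fibres are tori. So $\mathcal Z$ is geometrically integral.

**Step 1: $p$ is generically a product of unipotents.** Let $\Delta:M_m(D)\dashrightarrow D$ and $\Delta_A:M_d(A)\dashrightarrow A$ be the products of the pivots in Gaussian elimination. They are regular at $1$ and preserve reduced norms. Using the hyperbolic plane, put
$$\delta(y)=\operatorname{diag}(\Delta y,1,\dots,1,\overline{\Delta y}^{\,-1})\in U(A,*).$$
Embed $A\otimes K_1$ in $M_d(A)$. Consider all tuples $(u,s,z,b)$ with $u\in U(A,*)$, $s=s^*\in A^\times$, $z\in(A\otimes K_1)^\times$, $b\in K_1^\times$ and $\nu(\operatorname{Nrd}z)=\nu(b)$. On this variety define
$$\Psi(u,s,z,b)=u\;\delta\bigl(\tfrac{1+u}2\bigr)^{-1}\,\delta\bigl(s\,\Delta_A(z)\bigr).$$
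This map is regular at $(1,1,1,1)$, with value $1$. Its values have reduced norm $1$, so they lie in $G$.

The point $(1,1,1,1)$ lies in the closure of $\mathcal Z$: over $\mathbb C$, let $g\to1$ and take
$$s=1,\qquad z=x^{1/d},\qquad b=\operatorname{Nrd}z.\tag{6.2}$$
So $\Psi$ is defined at the generic point of $\mathcal Z$. There $\Delta_A(z)=\nu(z)$, and hence $\Psi=p$.

Over $F=K(\mathcal Z)$, join this generic point to $(1,1,1,1)$ as follows. For $u$ use the Cayley transform, and for $s$ use a line. By Hilbert 90, $z$ is $\operatorname{diag}(b\,\sigma(a)/a,1,\dots,1)$ times elementary matrices, where $\sigma$ generates $\operatorname{Gal}(K_1/K)$. Deform $a$, $b$ and the elementary entries linearly.

Composing this curve with $\Psi$ gives $p\in RG(F)=G(F)^+$. So $p$ has the required factorization on a dense open subset $\mathcal Z^0$.

**Step 2: local points.** The equations (6.1) are soluble at $v\in V_*$. By (6.2), they are soluble at any $v$ where $g$ is close to $1$.

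They are also soluble at a finite place $v$ that is unramified in $K'$ and $K_1$ and at which $g$ is integral. Indeed, Hilbert 90 for units gives $g=x_1/x_1^*$ with $x_1$ a unit of $L_v$. Take $s=x/x_1$. Then $x_1$ and $\operatorname{Nrd}x_1$ are units, hence $\nu$-norms. For almost all $v$ we can take $s=1$.

**Step 3: global points.** Suppose that $L_0$ is a field, and that we are given local solutions $(s_v,z_v,b_v)$ at all places, with $s_v=1$ almost everywhere.

Let $\chi$ be an idele class character defining $K_1$. By (6.1) and reciprocity, $\chi(N_{L_0/K}(s_v)_v)=1$. By class field theory, some $s\in L_0^\times$ differs from $s_v$ by a local $\nu$-norm at every place. Multiplying $s$ by a global norm, we make it close to $s_v$ on $V$.

Now $x/s$ and $\operatorname{Nrd}x/N_{L_0/K}(s)$ are norms everywhere locally. By Hasse's norm theorem they equal $\nu(z)$ and $\nu(b)$ for global $z,b$. By Hilbert 90 and weak approximation, we can take $z,b$ close to $z_v,b_v$ on $V$.

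**Step 4: the base point.** Start with $V_0$ consisting of $S$ and the places ramified in $K'$ or $K_1$. Choose $v_1\in V_*\setminus V_0$ at which $G$ splits. By strong approximation, choose $g_0\in G(K)$ in the open set $p(\mathcal Z^0)$ which is close to $1$ at $V_0$, has irreducible characteristic polynomial at $v_1$, and is integral outside $V_0\cup V_*$.

Steps 2 and 3 give $z_0\in\mathcal Z^0(K)$ over $g_0$. Add $v_1$ and the denominators of $g_0$ to $V_0$. Local solubility at $V_0$ and irreducibility at $v_1$ persist near $g_0$. So Steps 2 and 3 prove the lemma for $\mathcal Z^0$. ∎

*Proof of Proposition 6.1.* First we show that each $G(K_v)$ has bounded word length in $U^\pm(K_v)$. The length is finite by (K2). It is bounded near $1$ by the implicit function theorem, and hence on compact sets.

Since $G(K_v)/P^\pm(K_v)$ is compact, the length is bounded on the union of all conjugates of $U^\pm(K_v)$. So conjugation changes length by at most a fixed factor. Every unipotent element has conjugates near $1$, so unipotent elements have bounded length. The same then holds for root $SL_2$-subgroups, for a maximal split torus, and, by the Cartan decomposition, for $G(K_v)$.

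Now enlarge $V$ to contain $V_0\setminus S$, and choose $v_0\in V_*\setminus(V\cup S)$. Let $\gamma\in G(O)$ be close to $1$ at $V$. Use the bound just proved and strong approximation for $U^\pm$ away from $v_0$. They give a word $\xi$ of fixed length in $U^\pm(K)$ such that:

- $\gamma\xi$ is close to $1$ at $S$;
- the letters of $\xi$ are close to $1$ at $V$;
- the letters of $\xi$ are integral outside $V\cup S\cup\{v_0\}$.

Since $p$ is smooth, Lemma 6.3 gives $\gamma\xi g_0=p(z)$ with $z\in\mathcal Z(K)$ close to $z_0$ at $V$. The required expression is $\gamma=p(z)p(z_0)^{-1}\xi^{-1}$. ∎

## 7. Proof of Theorem 1

We return to the ultrapower. Let $V_0$ now be a fixed finite set of places outside $S$, containing the exceptions to all "almost all" statements used in this section. In particular, $G$ is quasi-split outside $S\cup V_0$.

Put $C_V=\widehat G_V\cap\ker\pi$. Write $\widetilde G$ and $C$ for $\widehat G_V$ and $C_V$ when $V$ is the set of all places outside $S$.

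**Lemma 7.1.** *Let $q$ be a level and $V$ an internally finite set of places outside $S$. There is a level $q'$ such that every $\gamma\in G(q')$ lies in $\overline F(q)C_{V'}$, for some internally finite $V'$ disjoint from $V\cup V_0$.*

*Proof.* Enlarge $V$ to contain $V_0$ and the places dividing $q$. Write $\gamma=\prod u_i$ by Proposition 6.1. Let $V'$ be the set of places outside $V\cup S$ at which some $u_i$ is not integral, and let $V''$ be the set of remaining places.

By Proposition 5.1, this word factors as $\gamma=\gamma_V\gamma_{V''}\gamma_{V'}$. For deep $q'$, continuity gives $\gamma_V\in\overline F(q)$, because the word $\prod u_i^0$ is freely trivial. The letters of $\gamma_{V''}$ lie in $\overline F(q)$. Finally, $\pi(\gamma_{V'})$ is integral. By Lemma 2.2, it equals $\pi(f)$ for some $f\in\overline F(q)\cap\widehat G_{V'}$. ∎

**Lemma 7.2.** *$C$ is central in $\widetilde G$.*

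*Proof.* Fix $c\in C$, $g\in U^\pm(\mathbf K)$ and a level $q$. Choose a multiple $q_1$ of $q$ with $gF(q_1)g^{-1}\subset F(q)$. Let $V$ contain the places dividing $q_1$ or the denominators of $g$.

Since $\pi(c)=1$, we have $c\in\overline F(q_1)G(q')$ for every $q'$. So Lemma 7.1 gives $c\in\overline F(q_1)c'$, with $c'\in C_{V'}$ and $V'\cap V=\varnothing$. By Proposition 5.1, $g$ acts on $c'$ in the same way as $s(g_{V'})\in\overline F(q)$. Hence $gcg^{-1}\in\overline F(q)c\overline F(q)$.

As $q$ is arbitrary, $g$ commutes with $c$. Now use the density of $U^\pm(\mathbf K)$ in $U^\pm(\mathbf A)$. ∎

We need three more published results. In the first two, $F$ is a field of characteristic zero.

- **(S1)** If $G_F$ is quasi-split, then $H_2(SL_2(F),\mathbb Z)\to H_2(G(F),\mathbb Z)$ is onto, where $SL_2$ is the subgroup of the highest absolute root (Steinberg, Moore, and Deodhar [De, §2]).
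- **(S2)** $H_2(SL_2(F),\mathbb Z)$ is generated by the Steinberg symbols $c(a,b)=\tilde h(a)\tilde h(b)\tilde h(ab)^{-1}$. Here $\tilde h(a)=\tilde w(a)\tilde w(-1)$ and $\tilde w(a)=\tilde x_+(a)\tilde x_-(-a^{-1})\tilde x_+(a)$. The kernel of its map onto $K_2(F)$ is $I^3(F)$, the cube of the fundamental ideal of the Witt ring [Su, §6].
- **(S3)** Let $B$ be an ultraproduct of rings of $S$-integers in number fields of degree at most $k$. The values of any Mennicke symbol on an ideal $\mathfrak q\subset B$ generate a group whose order is bounded in terms of $k$ alone. This follows from [Mo, §3], where the bound is deduced from first-order properties of these rings.

A *Mennicke symbol* is a function $[b/a]$ on coprime pairs $(a,b)\equiv(1,0)\pmod{\mathfrak q}$. It is multiplicative in $b$, invariant under $b\mapsto b+ta$ for $t\in\mathfrak q$, and invariant under $a\mapsto a+tb$ for $t\in B$.

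**Proposition 7.3.** *There is an integer $e_0$ with the following property. For every level $q$ and every internally finite $V'$ disjoint from $V_0$, the image of $C_{V'}$ in $\overline C=C/(C\cap\overline F(q))$ has order at most $e_0$.*

*Proof.* **Step 1: a subgroup $SL_2$ over an extension field.** Let $\beta$ be the highest relative root. Choose a triple $(Y,\beta^\vee,X)$ with $Y\in\mathfrak g_\beta(K)$. The product $x\circ y=\frac12[[x,X],y]$ makes $J=\mathfrak g_\beta$ a central simple Jordan algebra. It is a division algebra, since every nonzero element of $\mathfrak g_\beta(K)$ lies in such a triple.

By the Tits–Koecher construction [Ja, Ch. VIII], a subfield $L=K[x]$ of $J$ gives a homomorphism $\varphi:R_{L/K}SL_2\to G$ that sends $x_\pm$ into $\exp\mathfrak g_{\pm\beta}$. Suppose the generic minimal polynomial of $x$ is separable. Then the minimal idempotents of $L\otimes\overline K$ are primitive in $J\otimes\overline K$, so they are long root vectors. Thus each geometric factor of $\varphi$ is a long root $SL_2$.

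The variety of such elements $x$, together with a root of this polynomial, is geometrically integral. Indeed, the connected automorphism group of $J$ is transitive on primitive idempotents. So this variety has $K_v$-points for almost all $v$.

By weak approximation in $J$ and transfer, we obtain such an internal extension $L/\mathbf K$, of degree at most $\dim G$, with a place of local degree one over each $v\in V'$. Let $\Sigma'$ be an internal set consisting of one such place over each $v$.

**Step 2: generation by symbols.** For an internally finite set $\Sigma$ of places of $L$ outside $S$, let $L_\Sigma\supset O_\Sigma$ be the internal products of the completions and of their valuation rings.

The ring $R=L_\Sigma$ is von Neumann regular. Each residue field is a direct limit of rings $\epsilon R$ with $\epsilon$ idempotent. It is also an ultraproduct of nonarchimedean local fields, so it has $I^3=0$.

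Consider a functor that commutes with filtered colimits and finite products. An element that is trivial over every residue field is trivial on each piece of a finite idempotent decomposition of $R$, and hence is trivial. This applies to points modulo the subgroup generated by root elements. It also applies to $H_2$ of our perfect groups, and to cokernels of maps between such $H_2$'s.

By (S2), therefore, $H_2(SL_2(R))$ is generated by Steinberg symbols, and these are bimultiplicative and antisymmetric. For $R=L_{\Sigma'}=\mathbf A_{V'}$, (K2) and (S1) show that $U^\pm(R)$ generate $G(R)$ and that $H_2(SL_2(R))\to H_2(G(R))$ is onto. Here we use that split long root $SL_2$-subgroups over a field are conjugate, since they correspond to pairs of opposite parabolic subgroups of a fixed type.

The central extension $\widehat G_{V'}\to G(R)$ is perfect. To see this, take $t\in T(K)\cap G(K)^+$ with no root value equal to $1$. Its $V'$-part satisfies $[t_{V'},s(\exp Z)]=s(\exp((\gamma(t)-1)Z))$ for $Z\in\mathfrak g_\gamma(R)$. It follows that $C_{V'}$ is the image of $H_2(G(R))$.

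Put $\tilde x_\pm=s\circ\varphi\circ x_\pm$ on the adeles of $L$. Elements supported on disjoint sets of places of $L$ commute, because commuting perfect groups have commuting preimages in a central extension. The identities $\tilde x_\pm(a)=[\varphi(h(2))^{\pm1},\tilde x_\pm(a/3)]$ then show that these are the canonical Steinberg lifts.

Write $c_\Sigma(a,b)\in\overline C$ for the resulting symbol on $L_\Sigma^\times$. We have shown that the image of $C_{V'}$ is generated by values of $c_{\Sigma'}$. Each $c_\Sigma$ is locally constant, and $c_{\Sigma_1\sqcup\Sigma_2}=c_{\Sigma_1}c_{\Sigma_2}$.

**Step 3: relations.** Let $B$ be the ring of $S$-integers of $L$, and $\widehat B$ its ring of integral adeles. Choose a level $l$, not a unit in $B$, with $\tilde x_\pm(l\widehat B)\subset\overline F(q)$. Replacing $l$ by an internal power, we also have $\tilde h(u)\in\overline F(q)$ for all $u\in\widehat B^\times$ with $u\equiv1\pmod l$. Let $V(a)$ be the set of primes of $B$ dividing $a$. The following relations hold.

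1. If $\Sigma\cap V(l)=\varnothing$ and $u,u'\in O_\Sigma^\times$, then $c_\Sigma(u,u')=1$. Indeed, all letters of the defining word lie in $\overline F(q)$.
2. If $\Sigma\supset V(l)$ and $a,b\in L^\times$ are units outside $\Sigma$, then $c_\Sigma(a,b)=1$. Indeed, the global word equals $1$ in $G(\mathbf K)$, and its part outside $\Sigma$ lies in $\overline F(q)$.
3. If $a,b\in lO_\Sigma$, $a\in L_\Sigma^\times$ and $u=1+ab\in O_\Sigma^\times$, then $c_\Sigma(u,a)=1$.

For (3), the Steinberg relations give
$$\tilde x_+(a)\tilde x_-(b)=c(u,a/u)^{-1}\,\tilde x_-(b/u)\,\tilde h(u)\,\tilde x_+(a/u).$$
So $c_\Sigma(u,a/u)=1$. Now replace $(a,b)$ by $(au,b/u)$.

**Step 4: a Mennicke symbol.** For the ideal $l^2B$, define
$$[b/a]=c_{V(a)}(a,b),$$
with value $1$ if $a$ is a unit. This is multiplicative in $b$. For $t\in l^2B$, relation (3) gives $c_{V(a)}(1+at/b,a)=1$. This proves invariance under $b\mapsto b+ta$.

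If $b\ne0$, relation (2) gives $[b/a]=c_{V(b)}(a,b)^{-1}$. For $t\in B$, put
$$u=\frac{a+tb}a=1+l\cdot\frac{tb}{al}=1+\frac bl\cdot\frac{tl}a .$$
By (3), $c_{V(b)}(u,l)=c_{V(b)}(u,b/l)=1$. This proves invariance under $a\mapsto a+tb$.

It remains to show that every $c_\Sigma(x,y)$ lies in the group generated by the $[b/a]$. Extend $x,y$ by $1$, so that $\Sigma\supset V(l)$. Choose $a\in L^\times$ close to $x$ on $\Sigma$. Choose $b\in L^\times$ close to $y$ on $\Sigma$, and close to $1$ at the other places where $a$ is not a unit. By (2), $c_\Sigma(x,y)=c_{\Sigma_1}(b,a)$, where $\Sigma_1$ is disjoint from $V(l)$ and $a$ is a unit on $\Sigma_1$.

By bimultiplicativity, we may therefore assume that $\Sigma\cap V(l)=\varnothing$, that $x$ is integral, and that $y$ is a unit. Choose $a\in1+l^2B$ close to $x$ on $\Sigma$. Choose $b\in l^2B$ close to $y$ on $\Sigma$ and close to $1$ on $V(a)\setminus\Sigma$. Then (1) gives $[b/a]=c_\Sigma(x,y)$.

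Now (S3) proves the proposition. ∎

*Proof of Theorem 1.* The groups $C_{V'}$ form a directed family, so their union also has image of order at most $e_0$ in $\overline C$. By Lemma 7.1, for every level $q$ there is a level $q'$ with
$$[G(q'):G(q')\cap F(q)]\le e_0.\tag{7.1}$$

For ordinary integers $i,q$, let $Y_i(q)$ be the set of products of at most $i$ elements of $U^+(q)\cup U^-(q)$. We claim that some $i$ has the following property: for each $q$ there is $q'$ such that, among any $e_0+1$ elements of $G(q')$, two satisfy $\gamma^{-1}\gamma'\in Y_i(q)$.

Otherwise choose a counterexample $q_i$ for each $i$. Apply (7.1) to the level $(q_i)_i$, obtaining a level $(q'_i)_i$. In each $G(q_i')$ choose $e_0+1$ elements that violate the property. Their ultraproducts contradict (7.1).

Lemma 2.1, applied to $Y_i(q)\cap G(q')$, finishes the proof. ∎

*Proof of Corollary 2.* Let $O_K$ be the ring of integers of $K$. The groups $U^\pm(O_K)$ are finitely generated and nilpotent, hence boundedly generated. Choose $t\in T(O)$ that contracts $U^+$ at all finite places of $S$. Then $U^\pm(O)\subset\langle t\rangle U^\pm(O_K)\langle t\rangle$. So $G(O)$ is boundedly generated, by Theorem 1.

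Bounded generation is preserved by commensurability, quotients, and extensions with finite kernel. The assertion about lattices follows from Margulis's arithmeticity theorem and Godement's criterion. ∎

## 8. Reverse decomposition and Theorem 3

**Proposition 8.1.** *Let $N\le G(\mathbf K)$ be noncentral and normalized by some $G(q)$. Then $N$ contains some $F(q')$.*

*Proof.* By symmetry, it suffices to show that $N\cap U^+$ is open. The group $N$ is Zariski dense, so it meets the big Bruhat cell. Conjugation by $U^+(\mathbf K)$ affects neither the hypothesis nor this conclusion. So we may assume that $N$ contains $\sigma=wu$, where $u\in U^+(\mathbf K)$ and $w$ represents the longest Weyl element.

**Rank at least two.** Let $\beta$ be the highest root. Choose a root $\gamma\notin\mathbb Q\beta$ with $\langle\gamma,\beta^\vee\rangle=-1$. Take nonzero $Y\in\mathfrak g_\beta$ and $Z\in\mathfrak g_\gamma$, sufficiently divisible, and put $\tau=\exp Y$.

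Since $\tau$ is central in $U^+$, we have $\sigma\tau\sigma^{-1}\in\exp\mathfrak g_{-\beta}$. This element commutes with $\exp Z$. Therefore
$$[\exp Y,\exp Z]=[[\tau,\sigma],\exp Z]\in N.$$
We have $[Y,Z]\ne0$. Take further commutators until the last nonzero term of the lower central series of the Lie algebra generated by $Y,Z$ is reached. There the commutator is multilinear, so $N$ contains the line of a nonzero root vector.

For each root $\gamma$, let $\mathfrak a_\gamma\subset\mathfrak g_\gamma(\mathbf K)$ be the space of vectors whose lines lie in $N$. By Lemma 2.3, $[\mathfrak a_\gamma,\mathfrak g_\delta]\subset\mathfrak a_{\gamma+\delta}$ for $\delta\notin\mathbb Q\gamma$. By (2.1) and the Jacobi identity, this holds for all $\delta\ne-\gamma$.

Put $\mathfrak m_0=\{H\in\mathfrak m:[H,\mathfrak g_\delta]\subset\mathfrak a_\delta\text{ for all }\delta\}$. Then $[\mathfrak a_\gamma,\mathfrak g_{-\gamma}]\subset\mathfrak m_0$: use the Jacobi identity for $\delta\notin\mathbb Q\gamma$, and then (2.1) for the other $\delta$. So $\mathfrak m_0\oplus\bigoplus\mathfrak a_\gamma$ is a nonzero ideal of $\mathfrak g$. Lemma 2.3 finishes this case.

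**Rank one.** Let $\theta$ be conjugation by $w$. Take $\tau=u^{-1}tu$ with $t\in M'(j)$ and $j$ deep. Then
$$[\sigma,\tau]=\theta(t)\,u^{-1}t^{-1}u\in N\cap P^+ .\tag{8.1}$$
If $\theta$ is nontrivial on $M'$, Lemma 3.1(2) applies. This happens in case (a), and for generic $\sigma$ in case (b).

There remains case (c) with $\theta$ trivial on $M'$. Then (8.1) gives elements of $N\cap U^+$ arbitrarily close to $1$, with image $(1-t)\bar u$ in $\mathfrak g_\alpha$. Here $\bar u$ is the image of $u$, and it ranges over a Zariski dense set as $\sigma$ varies.

Commutators with one such element give an open subgroup of $\exp\mathfrak g_{2\alpha}$ inside $N$. So $\exp((1-t)\bar u)\in N$ for deep $t$. By symmetry, $N$ contains $\exp X$ for nonzero vectors $X\in\mathfrak g_{-\alpha}$ in a Zariski dense set of $\mathbf E$-directions.

Fix such an $X=\iota Y$, and compute through $\varphi_Y$. For $0\ne\lambda\in j\mathbf O$ and $z\in\{1,2\}$, the group $N$ contains
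$$\sigma'=[x_+(\lambda),x_-(z)]=\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad c=\lambda z^2,\quad a+d=2+\lambda^2z^2 .$$
Its Bruhat decomposition is $x_+(a/c)\,w'\,x_+(d/c)$. Take $\tau=x_+(-d/c)\,t\,x_+(d/c)$ with $t\in M'(j'\lambda^{2n})$, where $j'$ is deep and independent of $\lambda$. Then $[\sigma',\tau]$ lies in $N\cap U^+$, and its image in $\mathfrak g_\alpha$ is
$$(1-t)\Bigl(\lambda+\frac2{\lambda z^2}\Bigr)Y .$$
Subtract the value for $z=1$ from four times the value for $z=2$. We find that the image $\Lambda$ of $N\cap U^+$ contains $3\lambda(1-t)Y$.

Now take $\lambda=j\omega p$, where $\omega$ runs through a $\mathbb Z$-basis of $O$, and $p$ through the primes of Lemma 2.5 for a sufficiently deep level. That lemma and (2.2) give $c'\mathbf O(1-t_1)Y\subset\Lambda$ for some level $c'$.

Since $\Lambda$ is $M'(j)$-stable, it contains an open subgroup of $\mathbf EY$. The available vectors $Y$ span $\mathfrak g_\alpha$ over $\mathbf E$, so $\Lambda$ is open. The same argument applies to each $N\cap G(q_1)$, which satisfies the same hypothesis as $N$. Lemma 3.1(1) finishes the proof. ∎

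*Proof of Theorem 3.* Let $\sigma$ be a noncentral element of the ultrapower of $\Gamma$, and let $N$ be its normal closure there. Choose a finite-index normal subgroup $\Gamma_0$ of $G(O)$ contained in $\Gamma$. Let $N_0$ be the intersection of $N$ with the ultrapower of $\Gamma_0$.

The group $N_0$ is Zariski dense and has finitely many $G(\mathbf O)$-conjugates, all normal in the ultrapower of $\Gamma_0$. Their intersection contains their iterated commutator subgroup, so it is noncentral. By Proposition 8.1, $N\supset U^\pm(q)$ for some level $q$.

By countable saturation, the internal sets $U^\pm(q)$ consist of products of a bounded number of conjugates of $\sigma^{\pm1}$. This holds for every sequence $\sigma=(\sigma_i)$ of noncentral elements. So there is $r_1$ such that, for each noncentral $\sigma\in\Gamma$, some $U^+(q)\cup U^-(q)$ consists of products of at most $r_1$ conjugates of $\sigma^{\pm1}$. Theorem 1 now gives the first assertion.

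Part 1 follows because only finitely many cosets remain. For words, note that a nontrivial word takes a noncentral value, since $\Gamma$ contains a nonabelian free group.

For part 2, the ball of radius $r\|\sigma\|$ contains a finite-index subgroup, so the norm is bounded. If the norm is not discrete, noncentral elements have arbitrarily small norm. Every ball then contains a finite-index subgroup, so the norm is precompact. ∎
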